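\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\A{{\mathcal A}}
\def\M{{\mathcal M}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\fk{{\mathfrak k}}
\def\m{{\mathfrak m}}
\def\p{{\mathfrak p}}
\def\fv{{\mathfrak v}}
\def\G{{\Gamma}}
\def\Xtilde{{\widetilde{X}}}
\def\Ztilde{{\widetilde{Z}}}
\def\thetabar{{\overline{\theta}}}
\def\Sp{{\mathrm{Sp}}}
\def\PSp{{\mathrm{PSp}}}
\def\PSL{{\mathrm{PSL}}}
\def\PU{{\mathrm{PU}}}
\def\SO{{\mathrm{SO}}}

\newcommand\Hom{\operatorname{Hom}}
\newcommand\ad{\operatorname{ad}}
\newcommand\Ad{\operatorname{Ad}}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{bigtheorem}{Theorem}
\newtheorem{bigcorollary}[bigtheorem]{Corollary}

\begin{document}

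\title{K\"ahler Lattices in Lie Groups of Hermitian Type}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\tableofcontents

\section{Introduction}

The aim of this paper is to decide which lattices in semisimple Lie groups of
Hermitian type are fundamental groups of compact K\"ahler manifolds. In
particular, we show that the Siegel modular group $\Sp_4(\Z)$ is not one.

Let $G$ be a connected semisimple Lie group with trivial center and no compact
factors, and assume that its symmetric space $D$ is Hermitian. For a lattice
$\G$ in $G$, let $c(\G)$ be the complex codimension of the boundary of the
minimal compactification of $\G\backslash D$. Put $c(\G)=\infty$ when $\G$ is
cocompact. Toledo \cite{toledo} observed that many lattices that are not
cocompact are K\"ahler groups. The reason is that, when $c(\G)\ge 3$, a general
linear section of dimension two misses the boundary. His construction applies,
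for example, to $\Sp_{2g}(\Z)$ for $g\ge 3$. It gives no information when
$c(\G)\le 2$, as happens for $\Sp_4(\Z)$. We prove that in these cases no other
construction can succeed, even if normal singularities are allowed.

Call a group {\em weakly K\"ahler} if it is the fundamental group of a connected
normal compact complex space that has a K\"ahler resolution of singularities.
K\"ahler groups and fundamental groups of normal projective varieties are weakly
K\"ahler.

\begin{bigtheorem}
\label{thm:main}
For every lattice $\G$ in $G$, the following are equivalent:
\begin{enumerate}
\item $\G$ is the fundamental group of a smooth complex projective variety;
\item $\G$ is K\"ahler;
\item $\G$ is weakly K\"ahler;
\item $c(\G)\ge 3$.
\end{enumerate}
\end{bigtheorem}

The lattice may be reducible or non-arithmetic, and it may have torsion. The
implication from (4) to (1) is essentially Toledo's. Our contribution is that (3)
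implies (4).

Apart from the virtually free lattices in $\PSL_2(\R)$, there are three kinds of
irreducible lattice with $c(\G)\le 2$. We call them {\em exceptional}:
\begin{itemize}
\item[(a)] non-cocompact lattices in $\PU(2,1)$;
\item[(b)] irreducible non-cocompact lattices in $\PSL_2(\R)\times\PSL_2(\R)$;
\item[(c)] lattices in $\PSp_4(\R)$ that are, up to an automorphism of
$\PSp_4(\R)$, commensurable with $\PSp_4(\Z)$.
\end{itemize}
Theorem~\ref{thm:main} is deduced from a statement about extensions of these
groups.

\begin{bigtheorem}
\label{thm:ext}
Let $1\to N\to\pi\to\G\to 1$ be an extension of an exceptional lattice $\G$ in
$G$, and let $\g$ be the Lie algebra of $G$. If $H_1(N,\R)$ is finite dimensional
and $\Hom_{\G'}(H_1(N,\R),\g)=0$ for all finite index subgroups $\G'$ of $\G$,
then $\pi$ is not weakly K\"ahler.
\end{bigtheorem}

\begin{bigcorollary}
\label{cor:sp4}
No finite index subgroup of $\Sp_4(\Z)$ is a K\"ahler group, or the fundamental
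group of a normal projective variety. The same holds for the finite index
subgroups of $\Sp_4(\Z)\ltimes(\Z^4)^k$, and of every central extension of
$\Sp_4(\Z)$ by a finitely generated abelian group.
\end{bigcorollary}

By contrast, the lattices of $\Q$-rank one in $\PSp_4(\R)$ have $c(\G)=3$. So this
Lie group contains both K\"ahler and non-K\"ahler non-cocompact lattices.

The tools we use are well established. Simpson \cite{simpson} showed that a rigid
representation of a K\"ahler group comes from a variation of Hodge structure. He
used this to exclude rigid lattices in groups that are not of Hodge type. Carlson
and Toledo \cite{carlson-toledo} excluded other lattices by bounding the rank of a
harmonic map and factoring the map through a curve. For smooth varieties, the
groups in (a) and (b) can also be treated with the factorization theorems of
\cite{carlson-toledo} and of Corlette and Simpson \cite{corlette-simpson}.

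The main case is (c), which to our knowledge has not been decided before. The
group $\PSp_4(\R)$ is of Hodge type, and some of its lattices are K\"ahler, so an
obstruction cannot depend on the Lie group alone. We list the period domains on
which $G$ can act. Those that are not Hermitian have no horizontal surfaces, even
locally. The quotient of a Hermitian one by an exceptional lattice has no compact
surfaces. Either way, the period map factors through a curve.

The exceptional lattices are identified in Section~\ref{sec:boundary}. The period
map is constructed in Section~\ref{sec:period}, and its image is studied in
Section~\ref{sec:horizontal}. The theorems are proved in
Section~\ref{sec:proofs}. The appendix recalls Toledo's construction in a form
that allows torsion.

\section{Conventions}

The group $G$ is always as in the introduction. We fix a maximal compact subgroup
$K$, so that $D=G/K$, and write $\g=\fk\oplus\p$ for the Cartan decomposition. We
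give $\g$ the inner product defined by the Killing form and the Cartan involution.
Then $\fk$ is orthogonal to $\p$, and $\ad x$ is self-adjoint for $x\in\p$.

Lattices in $G$ are finitely generated and virtually torsion free. They are
Zariski dense by Borel's density theorem. Every lattice has a finite index
subgroup that is a product of irreducible lattices in factors of $G$.

Dimensions of complex spaces are complex dimensions. A finite index subgroup of a
weakly K\"ahler group is weakly K\"ahler, as one sees by pulling back the
resolution to the corresponding finite covering.

\section{Lattices with Large Boundary}
\label{sec:boundary}

For an irreducible non-cocompact lattice, the minimal compactification of
$\G\backslash D$ is a normal projective variety. When $\G$ is arithmetic, it is
the compactification of Baily and Borel \cite{baily-borel}, whose boundary is a
finite union of quotients of rational boundary components of $D$. Otherwise $D$ is
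a ball, by Margulis's arithmeticity theorem \cite{margulis}, and the boundary is a
finite set \cite{mok}. The number $c(\G)$ is unchanged by passing to a subgroup of
finite index, and $c(\G_1\times\G_2)=\min\{c(\G_1),c(\G_2)\}$.

\begin{proposition}
\label{prop:list}
An irreducible lattice $\G$ satisfies $c(\G)\le 2$ if and only if it is
exceptional or is a non-cocompact lattice in $\PSL_2(\R)$.
\end{proposition}

\begin{proof}
For an irreducible domain, the least codimension of a proper boundary component
is as follows \cite{wolf}:
$$
\begin{array}{|c|c|c|c|c|c|}
\hline
\mathrm{I}_{p,q} & \mathrm{II}_n\ (n\ge 5) & \mathrm{III}_n\ (n\ge 2) &
\mathrm{IV}_n\ (n\ge 5) & \mathrm{V} & \mathrm{VI} \\
\hline
p+q-1 & 2n-3 & n & n-1 & 11 & 17 \\
\hline
\end{array}
$$
It equals $1$ only for the disk. It equals $2$ only for the ball of dimension two
and the Siegel space of genus two.

Suppose that $G$ is not simple and that $\G$ is not cocompact. Then $\G$ is
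arithmetic in an isotropic $\Q$-simple group. A proper $\Q$-parabolic subgroup of
this group projects to a proper subgroup of every simple factor of $G$. Each
proper rational boundary component is therefore a product of proper boundary
components, one in each factor of $D$. So $c(\G)\le 2$ exactly when $D$ is a
product of two disks.

Finally, a non-cocompact lattice in $\PSp_4(\R)=\SO(3,2)^\circ$ is arithmetic in
the orthogonal group of a rational quadratic form in five variables. Isotropic
rational lines give boundary points, and isotropic rational planes give boundary
curves. So $c(\G)=2$ exactly when the form has Witt index two. In this case the
group is split over $\Q$, which is case (c).
\end{proof}

We need two properties of exceptional lattices. The first is that each contains a
copy of $\Z^2$, in the unipotent radical of the stabilizer of a cusp. The second
is infinitesimal rigidity. For non-cocompact lattices, it is due to Garland and
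Raghunathan \cite{garland-raghunathan} in real rank one. For higher rank see
\cite[Ch.~IX, \S6]{margulis}.

\begin{theorem}
\label{thm:rigid}
If $\G$ is an irreducible lattice in $G$ and $G\neq\PSL_2(\R)$, then
$H^1(\G,\g)=0$.
\end{theorem}

\section{The Period Map}
\label{sec:period}

This section is a version of Simpson's theorem that rigid representations are
variations of Hodge structure \cite[\S4]{simpson}. We give a direct proof, since
our hypothesis concerns a normal space and not its resolution.

\subsection{Period domains}

Let $a_0\in\fk$. Write $\g^t$ for the eigenspace of $\ad a_0$ on $\g_\C$ with
eigenvalue $it$. Say that $a_0$ is a {\em grading element} if
\begin{equation}
\label{eqn:grading}
\fk_\C=\bigoplus_{t\in 2\Z}\g^t,\qquad \p_\C=\bigoplus_{t\in 1+2\Z}\g^t,
\end{equation}
and $\g_\C$ is generated by $\g^{-1}\oplus\g^0\oplus\g^1$.

Let $V$ be the centralizer of a grading element in $K$. Then $G/V$ has a
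$G$-invariant complex structure whose holomorphic tangent space at the base point
is $\bigoplus_{t<0}\g^t$. A holomorphic map to $G/V$ will be called a {\em period
map} if the image of its differential at each point, translated to the base point,
is an abelian subspace of $\g^{-1}$.

\subsection{Harmonic maps}

Let $Z$ be a connected normal compact complex space, and let $p:X\to Z$ be a
resolution with $X$ K\"ahler. The fibers of $p$ are connected, so that
$\pi_1(X)\to\pi_1(Z)$ is surjective. Put $\pi=\pi_1(Z)$ and
$\Xtilde=X\times_Z\Ztilde$, where $\Ztilde$ is the universal covering of $Z$. The
manifold $\Xtilde$ is connected.

Suppose that $\rho:\pi\to G$ has Zariski dense image. By Corlette's theorem
\cite{corlette}, there is a $\rho$-equivariant harmonic map $u:\Xtilde\to G/K$.
Let $P\to\Xtilde$ be the pullback along $u$ of the principal $K$-bundle $G\to
G/K$. It comes with an equivariant map $P\to G$. Pull back the Maurer--Cartan form
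of $G$ to $P$. Its $\fk$-part defines a metric connection $\nabla$, and its
$\p$-part defines a $1$-form $\psi$.

These descend to $X$. The flat bundle $E$ on $X$ associated to $\Ad\circ\rho$ is
thus an orthogonal sum $E_\fk\oplus E_\p$. The connection $\nabla$ preserves the
summands, $\psi$ has values in $E_\p$, and the flat connection is
$$
d_E=\nabla+\ad\psi.
$$
Write $\psi=\theta+\thetabar$, where $\theta$ has type $(1,0)$. The theorem of Siu
and Sampson \cite{sampson} (see also \cite[Ch.~6]{abckt}) says that $u$ is
pluriharmonic and that
\begin{equation}
\label{eqn:sampson}
d_\nabla\theta=0,\qquad [\theta,\theta]=0.
\end{equation}
The K\"ahler identities then give $\nabla^\ast\theta=\nabla^\ast\thetabar=0$.

Consider the real $E_\p$-valued form
$$
\eta=i(\theta-\thetabar).
$$
It is $d_E$-closed, because (\ref{eqn:sampson}) gives
$d_E\theta=[\thetabar,\theta]=[\theta,\thetabar]=d_E\thetabar$.

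\begin{lemma}
\label{lem:descent}
The form $\theta$ pulls back to zero on every complex manifold that maps
holomorphically into a fiber of $p$. The class of $\eta$ lies in the image of
$H^1(\pi,\g)\to H^1(X,E)$.
\end{lemma}

\begin{proof}
Let $F$ be a fiber of $\Xtilde\to\Ztilde$ and let $x\in F$. Since $u$ is
pluriharmonic, the squared distance from $u(x)$ pulls back to a plurisubharmonic
function on $\Xtilde$. This function is constant on the compact connected analytic
set $F$. So $u$ is constant on $F$, which gives the first assertion.

It follows that the local primitives of $\eta$, written in a flat frame, are
locally constant along $F$. The primitives that vanish along $F$ trivialize the
restriction to $F$ of the torsor of local primitives. The class of $\eta$ therefore
restricts to zero on every fiber of $p$. By proper base change and the Leray
spectral sequence, it comes from $H^1(Z,\Ad\circ\rho)=H^1(\pi,\g)$.
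\end{proof}

\begin{lemma}
\label{lem:parallel}
If $H^1(\pi,\g)=0$, then there is a section $a$ of $E_\fk$ with $\nabla a=0$ and
$[a,\theta]=-i\theta$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:descent}, we can write $\eta=d_E(a+b)$, where $a$ is a section
of $E_\fk$ and $b$ is a section of $E_\p$. Denote the $L^2$ inner product on $X$ by
$(\ ,\ )$. Since $\eta$ has values in $E_\p$ and $\nabla^\ast\eta=0$,
$$
(\eta,d_Eb)=(\eta,\nabla b)=0.
$$
Since $\nabla^\ast\psi=0$ and $\ad\psi$ is self-adjoint, the divergence of the
scalar $1$-form $\langle[\psi,a],b\rangle$ is
$$
\langle\nabla a,[\psi,b]\rangle+\langle[\psi,a],\nabla b\rangle
=\langle d_Ea,d_Eb\rangle.
$$
Hence $(d_Ea,d_Eb)=0$. Subtracting, we obtain $(d_Eb,d_Eb)=0$, so that
$\eta=d_Ea$. The two components of this equation are $\nabla a=0$ and
$[\psi,a]=\eta$. The $(1,0)$ part of the second is $[\theta,a]=i\theta$.
\end{proof}

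\subsection{Construction of the period map}

\begin{proposition}
\label{prop:period}
If $\rho:\pi\to G$ has Zariski dense image and $H^1(\pi,\g)=0$, then there are a
grading element $a_0$ and a $\rho$-equivariant period map $\Xtilde\to G/V$. The
period map is constant on the fibers of $\Xtilde\to\Ztilde$.
\end{proposition}

\begin{proof}
Regard the section $a$ of Lemma~\ref{lem:parallel} as a $\pi$-invariant and
$K$-equivariant function $P\to\fk$. Since $a$ is parallel, its values form a single
$K$-orbit. Choose $a_0$ in this orbit. Its centralizer $V$ in $K$ is connected,
being the centralizer of a torus in a compact connected group. So $Q=a^{-1}(a_0)$
is a connected, $\pi$-stable principal $V$-subbundle of $P$. It is preserved by
$\nabla$.

Let $\fv$ be the Lie algebra of $V$ and put $\m=\g^{-1}\cap\p_\C$. On $Q$, the
connection form takes values in $\fv$ and $\theta$ takes values in $\m$. Let $\h$
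be the real subalgebra of $\g$ whose complexification is generated by $\fv_\C$,
$\m$ and $\overline{\m}$. Let $H$ be the corresponding connected subgroup. The
Maurer--Cartan form of $G$ pulls back to an $\h$-valued form on $Q$. Since $Q$ is
connected, its image in $G$ lies in a single coset $gH$.

This image is stable under $\rho(\pi)$, so $\rho(\pi)\subseteq gHg^{-1}$. Zariski
density implies that $\Ad(g)\h$ is an ideal of $\g$. Thus $H$ is a product of
simple factors of $G$. It contains a Zariski dense subgroup, so $\h=\g$.

Consequently, $\g_\C$ is spanned by iterated brackets of elements of $\fv_\C$,
$\m$ and $\overline{\m}$. Such a bracket lies in some $\g^t$ with $t\in\Z$. The
parity of $t$ is that of the number of its entries that lie in $\p_\C$. This proves
(\ref{eqn:grading}). So $a_0$ is a grading element, and $\g^{-1}=\m$.

The map $Q\to G$ induces an equivariant map $\Xtilde=Q/V\to G/V$ whose differential
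is $\theta+\thetabar$. It is holomorphic because $\theta$ has values in $\g^{-1}$.
It is a period map because $[\theta,\theta]=0$. The last assertion follows from
Lemma~\ref{lem:descent}.
\end{proof}

\section{Images of Period Maps}
\label{sec:horizontal}

In this section, $G$ is one of $\PU(2,1)$, $\PSL_2(\R)^2$ and $\PSp_4(\R)$. The
root system of $\g_\C$ is then $A_2$, $A_1\times A_1$ or $C_2$.

\begin{lemma}
\label{lem:gradings}
For each grading element, either $V=K$, or every abelian subspace of $\g^{-1}$ has
dimension at most one.
\end{lemma}

\begin{proof}
Choose a Cartan subalgebra of $\g_\C$ that contains $a_0$. Choose simple roots
$\alpha,\beta$ whose root spaces have degrees $d_\alpha,d_\beta\ge 0$. If
$d_\alpha\ge 2$, then $\alpha$ does not occur in any root of degree $0$ or $\pm 1$,
and $\g^{-1}\oplus\g^0\oplus\g^1$ generates a proper subalgebra. The same applies
to $\beta$. So $d_\alpha,d_\beta\in\{0,1\}$.

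If no root has degree $\ge 2$, then $\fk_\C=\g^0$ and $V=K$. This is always so in
type $A_1\times A_1$. In type $C_2$, take $\alpha$ to be short, so that the
positive roots are $\alpha$, $\beta$, $\alpha+\beta$ and $2\alpha+\beta$. The
remaining cases are:
$$
\begin{array}{|c|c|c|}
\hline
\text{type} & (d_\alpha,d_\beta) & \text{roots of degree } 1\\
\hline
A_2 & (1,1) & \alpha,\ \beta\\
C_2 & (1,1) & \alpha,\ \beta\\
C_2 & (1,0) & \alpha,\ \alpha+\beta\\
\hline
\end{array}
$$
In each row there are two roots of degree $1$, and their sum is a root. So
$\g^{-1}$ has dimension two and is not abelian.
\end{proof}

\begin{lemma}
\label{lem:compact}
Let $\G$ be a torsion free exceptional lattice. In case (c), assume that it is
contained in $\PSp_4(\Z)$. For every $G$-invariant complex structure on $D$, the
compact analytic subsets of $\G\backslash D$ have dimension at most one.
\end{lemma}

\begin{proof}
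In cases (a) and (b), $\G\backslash D$ is a connected non-compact surface, and the
assertion is clear.

In case (c), the two invariant complex structures are conjugate and have the same
analytic subsets. So we may use the standard one. There is then a finite map from
$\G\backslash D$ to the coarse moduli space $\A_2$ of principally polarized abelian
surfaces. It suffices to prove the assertion for $\A_2$, where it is classical. We
recall the argument.

Let $\Delta\subset\A_2$ be the locus of products of elliptic curves. It is the zero
set of the modular form $\chi_{10}$, and its complement $\M_2$ is affine
\cite{igusa:moduli,igusa:forms}. The $j$-invariants of the two factors give a
finite surjective map $\C^2\to\Delta$. So neither $\M_2$ nor $\Delta$ contains a
compact analytic set of positive dimension. If $S\subseteq\A_2$ were an irreducible
compact analytic set of dimension $\ge 2$, it would have to meet $\Delta$. Since
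$\Delta$ is locally defined, as a set, by one equation, $S\cap\Delta$ would be a
compact analytic subset of $\Delta$ of positive dimension. This is impossible.
\end{proof}

\begin{proposition}
\label{prop:factor}
Let $\G$ be as in Lemma~\ref{lem:compact}. If $\pi$ is weakly K\"ahler,
$\rho:\pi\to\G$ is surjective and $H^1(\pi,\g)=0$, then $\rho$ is a composite of
surjections
$$
\pi\to\pi_1(B)\to\G,
$$
where $B$ is a compact Riemann surface of genus at least two.
\end{proposition}

\begin{proof}
Write $\pi=\pi_1(Z)$ and choose $p:X\to Z$ as in Section~\ref{sec:period}. Apply
Proposition~\ref{prop:period}. The group $\G$ acts freely and properly
discontinuously on $G/V$, so $Y=\G\backslash G/V$ is a complex manifold. The period
map descends to a holomorphic map $f:X\to Y$. By equivariance, the composite
$\pi_1(X)\to\pi_1(Y)\to\G$ is $\rho\circ p_\ast$.

The image of $f$ is a compact analytic set, by Remmert's theorem. Its dimension is
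at most one. This follows from Lemma~\ref{lem:compact} when $V=K$, and from
Lemma~\ref{lem:gradings} otherwise. Since $\rho$ is non-trivial, $f$ is not
constant. In the Stein factorization $X\to B\to Y$, the space $B$ is therefore a
compact Riemann surface. The map $X\to B$ has connected fibers, so it is surjective
on fundamental groups.

The map $f$ is constant on the fibers of $p$. These are connected and $B\to Y$ is
finite, so $X\to B$ descends to a continuous map $Z\to B$. As $p_\ast$ is
surjective, this gives the required factorization. The genus of $B$ is at least two
because $\G$ is not abelian.
\end{proof}

\section{Proofs of the Main Results}
\label{sec:proofs}

\subsection{Extensions of exceptional lattices}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
Suppose that $\pi$ is weakly K\"ahler. We may replace $\G$ by a finite index
subgroup and $\pi$ by its inverse image, and we may apply an automorphism of $G$.
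So we may assume that $\G$ is as in Lemma~\ref{lem:compact}. In the
inflation--restriction sequence
$$
H^1(\G,\g)\to H^1(\pi,\g)\to\Hom_\G(H_1(N,\R),\g),
$$
the first term vanishes by Theorem~\ref{thm:rigid} and the last vanishes by
hypothesis. Proposition~\ref{prop:factor} therefore gives surjections
$\pi\to\pi_1(B)\to\G$.

Let $N_B$ be the kernel of $\pi_1(B)\to\G$. It is a quotient of $N$. It is
non-trivial, because $\G$ contains $\Z^2$ and $\pi_1(B)$ does not. It has infinite
index in $\pi_1(B)$, and so is free. A non-trivial finitely generated normal
subgroup of a hyperbolic surface group has finite index \cite{greenberg}. So $N_B$
is free of infinite rank. This contradicts the finite dimensionality of
$H_1(N,\R)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sp4}]
Each group in the statement has a finite index subgroup that maps onto a torsion
free finite index subgroup $\G$ of $\Sp_4(\Z)$, with finitely generated abelian
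kernel $N$. The group $\G$ embeds in $\PSp_4(\R)$ as an exceptional lattice. The
module $H_1(N,\R)$ is a sum of modules of dimension $1$ or $4$. The module $\g$ has
dimension $10$, and it is irreducible under every finite index subgroup of $\G$. So
Theorem~\ref{thm:ext} applies.
\end{proof}

\subsection{Free factors}

It remains to treat lattices with a virtually free factor. For K\"ahler groups, the
next result is contained in a theorem of Johnson and Rees \cite{johnson-rees}.

\begin{lemma}
\label{lem:free}
If $F$ is a free group of finite rank at least two and $\Lambda$ is a finitely
generated group, then $F\times\Lambda$ is not weakly K\"ahler.
\end{lemma}

\begin{proof}
Suppose that $\pi_1(Z)=F\times\Lambda$, with $p:X\to Z$ as before. All cohomology
groups in this proof have real coefficients. The subspace $U=H^1(F)$ of $H^1(X)$
has dimension at least two, and the cup product vanishes on it. By Catanese's
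isotropic subspace theorem \cite{catanese} (see also \cite[Ch.~2]{abckt}), there is
a surjective holomorphic map $q:X\to B$ to a curve of genus at least two with
$U\subseteq q^\ast H^1(B)$.

The map $q$ is constant on each fiber of $p$. Otherwise, a K\"ahler resolution of a
component of that fiber would map onto $B$, and $H^1(B)$ would inject into its
cohomology. This is impossible, since $U$ restricts to zero on the fiber. So $q$
descends to $Z$, and we may regard $W=H^1(B)$ as a subspace of $H^1(Z)=U\oplus
H^1(\Lambda)$ that contains $U$.

The cup products of elements of $W$ span the image of $H^2(B)$ in $H^2(Z)$. This
image has dimension exactly one, because $H^2(B)\to H^2(X)$ is injective. So $W\neq
U$, and $W$ contains a non-zero element $v$ of $H^1(\Lambda)$. By the K\"unneth
formula, cup product with $v$ is injective from $U$ to $H^2(F\times\Lambda)$. The
natural map $H^2(\pi_1(Z))\to H^2(Z)$ is injective as well. So the cup products of
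elements of $W$ span a space of dimension at least two, a contradiction.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (1) implies (2), and (2) implies (3). That (4) implies (1) is shown in the
appendix.

Suppose that $c(\G)\le 2$. Then $\G$ has a finite index subgroup
$\G_1\times\Lambda$, where $\G_1$ is a torsion free irreducible lattice in a factor
$G_1$ of $G$, $c(\G_1)\le 2$, and $\Lambda$ is finitely generated. By
Proposition~\ref{prop:list}, $\G_1$ is either a non-abelian free group or
exceptional. In the first case, apply Lemma~\ref{lem:free}. In the second, $\G_1$
acts trivially on $H_1(\Lambda,\R)$, and no finite index subgroup of $\G_1$ fixes a
non-zero vector in the Lie algebra of $G_1$. So Theorem~\ref{thm:ext} applies with
$N=\Lambda$. In both cases, $\G_1\times\Lambda$ is not weakly K\"ahler, and hence
neither is $\G$. Thus (3) implies (4).
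\end{proof}

\appendix

\section{Lattices with Small Boundary}

We recall why a lattice with $c(\G)\ge 3$ is the fundamental group of a smooth
projective variety. The argument is Toledo's \cite{toledo}, combined with a
standard device for removing torsion.

Choose a torsion free normal subgroup $\G'$ of finite index in $\G$, and put
$\Phi=\G/\G'$. By a theorem of Serre \cite{serre}, $\Phi$ acts freely on a simply
connected smooth projective variety $T$ of dimension at least two. The diagonal
action of $\G$ on $D\times T$ is then free. So
$$
M=\G\backslash(D\times T)
$$
is a smooth quasi-projective variety with fundamental group $\G$. If $\G$ is
cocompact, then $M$ is projective and we are done.

Otherwise, let $(\G'\backslash D)^\ast$ be the minimal compactification. The
quotient of $(\G'\backslash D)^\ast\times T$ by $\Phi$ is a projective variety that
contains $M$ as the complement of a closed subset of codimension $c(\G)\ge 3$. A
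general linear section $S$ of dimension two misses this subset. By Bertini's
theorem, $S$ is a smooth projective surface. The Lefschetz theorem for smooth
quasi-projective varieties \cite[Part~II, \S5.1]{goresky-macpherson} says that
passing to a general hyperplane section of a variety of dimension at least three
does not change the fundamental group. Hence $\pi_1(S)\cong\pi_1(M)=\G$.

\begin{thebibliography}{99}

\bibitem{abckt}
J.~Amor\'os, M.~Burger, K.~Corlette, D.~Kotschick, D.~Toledo:
{\em Fundamental groups of compact K\"ahler manifolds}, Math.\ Surveys and
Monographs 44, Amer.\ Math.\ Soc., 1996.

\bibitem{baily-borel}
W.~Baily, A.~Borel:
{\em Compactification of arithmetic quotients of bounded symmetric domains},
Ann.\ of Math.\ 84 (1966), 442--528.

\bibitem{carlson-toledo}
J.~Carlson, D.~Toledo:
{\em Harmonic mappings of K\"ahler manifolds to locally symmetric spaces},
Publ.\ Math.\ IH\'ES 69 (1989), 173--201.

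\bibitem{catanese}
F.~Catanese:
{\em Moduli and classification of irregular Kaehler manifolds (and algebraic
varieties) with Albanese general type fibrations}, Invent.\ Math.\ 104 (1991),
263--289.

\bibitem{corlette}
K.~Corlette:
{\em Flat $G$-bundles with canonical metrics}, J.\ Differential Geom.\ 28 (1988),
361--382.

\bibitem{corlette-simpson}
K.~Corlette, C.~Simpson:
{\em On the classification of rank-two representations of quasiprojective
fundamental groups}, Compos.\ Math.\ 144 (2008), 1271--1331.

\bibitem{garland-raghunathan}
H.~Garland, M.~S.~Raghunathan:
{\em Fundamental domains for lattices in ($\R$-)rank 1 semisimple Lie groups},
Ann.\ of Math.\ 92 (1970), 279--326.

\bibitem{goresky-macpherson}
M.~Goresky, R.~MacPherson:
{\em Stratified Morse theory}, Springer, 1988.

\bibitem{greenberg}
L.~Greenberg:
{\em Discrete groups of motions}, Canad.\ J.\ Math.\ 12 (1960), 415--426.

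\bibitem{igusa:moduli}
J.~Igusa:
{\em Arithmetic variety of moduli for genus two}, Ann.\ of Math.\ 72 (1960),
612--649.

\bibitem{igusa:forms}
J.~Igusa:
{\em On Siegel modular forms of genus two}, Amer.\ J.\ Math.\ 84 (1962), 175--200.

\bibitem{johnson-rees}
F.~E.~A.~Johnson, E.~Rees:
{\em On the fundamental group of a complex algebraic manifold}, Bull.\ London
Math.\ Soc.\ 19 (1987), 463--466.

\bibitem{margulis}
G.~Margulis:
{\em Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{mok}
N.~Mok:
{\em Projective algebraicity of minimal compactifications of complex-hyperbolic
space forms of finite volume}, in Perspectives in analysis, geometry, and
topology, Progr.\ Math.\ 296, Birkh\"auser, 2012, 331--354.

\bibitem{sampson}
J.~Sampson:
{\em Applications of harmonic maps to K\"ahler geometry}, Contemp.\ Math.\ 49
(1986), 125--134.

\bibitem{serre}
J.-P.~Serre:
{\em Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$},
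Symposium internacional de topolog\'{\i}a algebraica, Mexico City, 1958, 24--53.

\bibitem{simpson}
C.~Simpson:
{\em Higgs bundles and local systems}, Publ.\ Math.\ IH\'ES 75 (1992), 5--95.

\bibitem{toledo}
D.~Toledo:
{\em Examples of fundamental groups of compact K\"ahler manifolds}, Bull.\ London
Math.\ Soc.\ 22 (1990), 339--343.

\bibitem{wolf}
J.~Wolf:
{\em Fine structure of Hermitian symmetric spaces}, in Symmetric spaces, Marcel
Dekker, 1972, 271--357.

\end{thebibliography}

\end{document}
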